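\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\len}{length}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
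\newcommand{\U}{\mathcal{U}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ov}{\overline}
\newcommand{\til}{\widetilde}
\newcommand{\rb}{\overline{\rho}}

\title{Automorphy lifting with irreducible image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $F$ be a CM or totally real field and $p$ any prime. We prove an automorphy lifting theorem for regular ordinary $p$-adic Galois representations over $F$, of any dimension and with no self-duality condition, in which the only hypothesis on the residual image is irreducibility over $F(\zeta_{p^\infty})$. We also remove the adequacy hypothesis in the Fontaine--Laffaille case.
\end{abstract}

\maketitle
\tableofcontents

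\section{Introduction}

The automorphy lifting theorems of \cite{ACC} apply to regular Galois representations of a CM field which need not be conjugate self-dual. They require the residual image to be enormous, and Miagkov and Thorne \cite{MT} showed that it suffices for it to be adequate. Here we show that irreducibility is enough. In the ordinary case we also remove all the other conditions on the residual image and on $p$. Write $F_\infty=F(\zeta_{p^\infty})$, and let $n\geq 2$.

\begin{thm}\label{main1}
Let $F$ be an imaginary CM or totally real field, $p$ any prime, and $\rho:G_F\to\GL_n(\ov\Q_p)$ a continuous representation with the following properties.
\begin{enumerate}
\item $\rho$ is ramified at only finitely many places.
\item $\rho$ is ordinary of some weight $\lambda\in(\Z^n_+)^{\Hom(F,\ov\Q_p)}$. That is, for $v\mid p$ the restriction $\rho|_{G_{F_v}}$ is conjugate to an upper triangular representation whose diagonal characters $\psi_{v,1},\dots,\psi_{v,n}$ satisfy
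\[\psi_{v,i}(\Art_{F_v}(x))=\prod_{\tau:F_v\to\ov\Q_p}\tau(x)^{-(\lambda_{\tau,n-i+1}+i-1)}\]
for $x$ in an open subgroup of $\OO_{F_v}^\times$.
\item $\rb|_{G_{F_\infty}}$ is absolutely irreducible.
\item $\rb\cong\ov{r_\iota(\pi)}$ for some $\iota:\ov\Q_p\cong\C$ and some $\iota$-ordinary regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$.
\end{enumerate}
Then $\rho\cong r_\iota(\Pi)$ for an $\iota$-ordinary cuspidal automorphic representation $\Pi$ of $\GL_n(\A_F)$ of weight $\iota\lambda$. It is unramified at each finite place $v\nmid p$ at which $\rho$ and $\pi$ are unramified.
\end{thm}

If $p\nmid n$, then by Clifford theory condition (3) is equivalent to the absolute irreducibility of $\rb|_{G_{F(\zeta_p)}}$.

\begin{thm}\label{main2}
Let $F$ be an imaginary CM or totally real field, $p$ a prime unramified in $F$, and $\rho:G_F\to\GL_n(\ov\Q_p)$ a continuous representation with the following properties.
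\begin{enumerate}
\item $\rho$ is ramified at only finitely many places.
\item $\rho$ is crystalline above $p$, with $HT_\tau(\rho)=\{\lambda_{\tau,i}+n-i\}_{1\le i\le n}$ for a dominant weight $\lambda$ such that $\lambda_{\tau,1}-\lambda_{\tau,n}<p-n$ for all $\tau$.
\item $\rb|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and $\rb$ is decomposed generic in the sense of \cite[Definition 4.3.1]{ACC}.
\item $\rb\cong\ov{r_\iota(\pi)}$ for some $\iota$ and some regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$ of weight $\iota\lambda$, unramified above $p$.
\end{enumerate}
Then $\rho\cong r_\iota(\Pi)$ for a cuspidal automorphic representation $\Pi$ of weight $\iota\lambda$. It is unramified above $p$ and at each finite place at which $\rho$ and $\pi$ are unramified.
\end{thm}

Theorem \ref{main1} removes four hypotheses from \cite[Theorem 1.3]{MT}: that $\rb(G_{F(\zeta_p)})$ is adequate, that $\rb$ is decomposed generic, that some element outside $G_{F(\zeta_p)}$ acts as a scalar, and that $p>n$. In particular it allows $p=2$, $p\mid n$ and $\zeta_p\in F$. Theorem \ref{main2} removes adequacy, the scalar element and the bound $p>n^2$ from \cite[Theorem 1.2]{MT}, and allows the Hodge--Tate weights to differ by as much as $p-2$. We do not treat residual representations which are reducible over $F_\infty$, and we have not removed genericity from Theorem \ref{main2}.

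Among later results without self-duality, those of Matsumoto \cite{Mat} retain $p>n$, adequacy and genericity. For $n=2$, small primes and fields containing $\zeta_p$ are considered by Allen, Khare and Thorne \cite{AKT}. In the conjugate self-dual case there are theorems for all $p$ under variants of adequacy \cite{Tho17,BCGP}. A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW1,AHTW2} dispense with residual hypotheses in their work on local-global compatibility and adjoint Selmer groups. They work up to bounded $p$-power torsion, whereas we need information in characteristic $p$.

Let us describe the proof. At the Taylor--Wiles places of \cite{Tho12,MT}, inertia acts by a scalar on a generalized eigenspace of Frobenius. Such places only see the semisimple part of $\rb(\Frob_v)$, which is why adequacy is needed. We ask instead that a generator of tame inertia act as a \emph{polynomial in Frobenius}, and take the $n$ coefficients of the polynomial as patching variables. In other words, we replace the variety of commuting pairs by the group scheme of regular centralizers. A dual Selmer class $\psi$ can then be killed if $\tr(\psi(g)\rb(g))\neq0$ for some $g\in G_{F_\infty}$, and irreducibility provides such elements.

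No level subgroup corresponds to this local condition. Its automorphic counterpart, constructed in \S\ref{sec:local}, is a flat deformation of the compact induction of the trivial representation of $\GL_n(\OO_{F_v})$. To first order, such deformations are classes in Venkatesh's derived Hecke algebra \cite{Ven}. Flatness keeps the complexes to be patched of bounded size, for every $p$.

We obtain local-global compatibility only where certain Hecke operators are invertible. At the Taylor--Wiles places these are discriminants, used for a related purpose in \cite{NT,AHTW2}. At $p$ we use the operator of \cite{AHTW1}, after removing a constant factor from their vanishing theorem. We patch three times, to ensure that these operators are nonzero at all the points which matter, and then apply Taylor's Ihara avoidance \cite{Tay} in the form given in \cite[\S6.3]{ACC}. The patching follows Calegari--Geraghty \cite{CG}, with ultrafilters as in \cite{Sch18}. We have to work at a level which is not neat. For this we use Smith theory as in \cite{TV}, extending a result proved for $n=2$ in \cite[\S5.3]{AKT}.

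\subsection{Notation}
Our normalizations are those of \cite{ACC}. Frobenius elements are geometric, $\Art$ takes uniformizers to Frobenius elements, and $\epsilon$ is the cyclotomic character. We fix a large finite extension $E/\Q_p$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $k$. The residue field at a place $v$ is $k_v$, of order $q_v$. For a prime $l$, the set of places of $F$ above $l$ is $S_l$.

The diagonal torus of $\GL_n$ is $T_n$. The group $\Iw_v(b,c)\subset\GL_n(\OO_{F_v})$ consists of the matrices which are upper triangular modulo $\varpi_v^c$ and unipotent upper triangular modulo $\varpi_v^b$. We put $\Iw_v=\Iw_v(0,1)$ and $\Iw_{v,1}=\Iw_v(1,1)$. The spherical Hecke algebra over $\OO$ away from a set $S$ is $\TT^S$, and the Hecke polynomial at $v$ is
\[H_v(Y)=\sum_{i=0}^n(-1)^iq_v^{i(i-1)/2}T_{v,i}Y^{n-i}.\]
A matrix over a domain is called \emph{separable} if its eigenvalues are distinct.

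\section{Representation theory of $\GL_n(F_v)$ over Artinian rings}\label{sec:local}

Let $v\nmid p$, $q=q_v$, $G=\GL_n(F_v)$ and $K=\GL_n(\OO_{F_v})$. Fix a uniformizer $\varpi_v$ and a generator $u$ of $k_v^\times$. Let $\Xi=T_n(F_v)/(T_n(F_v)\cap\Iw_{v,1})$. Let $X_i$ and $t_i$ be the elements of $\Xi$ with $\varpi_v$, respectively $u$, in position $i$ and $1$ elsewhere.

For a ring $A$, the Hecke algebra $\mathcal H$ of $(G,\Iw_{v,1})$ acts on the right on the permutation module $A[G/\Iw_{v,1}]$. By \cite{Vig} it has a basis $(T_w)$ indexed by $\Xi\rtimes S_n$, and is defined by the relations
\begin{equation}\label{eq:hecke}
T_wT_{w'}=T_{ww'}\ \text{ if the lengths add},\qquad T_s^2=qT_{s^2}+c_sT_s.
\end{equation}
Here $s$ lifts a simple affine reflection, and $c_s\in\Z[T_n(k_v)]$ is a multiple of one of the elements $c_{ij}=\sum_{m=0}^{q-2}(t_i/t_j)^m$, $i\neq j$. If $q=1$ in $A$, then $t\mapsto T_t$, for $t$ dominant, extends to the Bernstein homomorphism $A[\Xi]\to\mathcal H\otimes A$. We let $\Xi$ act through it. Put
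\[Z=\OO[X_1^{\pm1},\dots,X_n^{\pm1}]^{S_n},\qquad D=\prod_{i<j}(X_i-X_j)^2\in Z.\]
Let $\fa=(a_0,\dots,a_{n-1})$ and, for $r\ge1$,
\[A_r=\OO[a_0,\dots,a_{n-1}]/(p^r,\fa^r),\qquad P(X)=1+\sum_{j=0}^{n-1}a_jX^j.\]

\begin{prop}\label{prop:U}
Suppose that $q-1$ is divisible by a sufficiently large power of $p$, depending only on $n$, $p$ and $r$. Then the operators $t_iP(X_i)^{-1}$ define an action of $T_n(k_v)$ on $A_r[G/\Iw_{v,1}]$. Its module of coinvariants $\I$ has an $A_r$-submodule $\U$, stable under $G$ and $Z$, such that:
\begin{enumerate}
\item $\U$ is free over $A_r$.
\item $\U/\fa\U\cong(\OO/p^r)[G/K]$, with the $i$-th elementary symmetric function of the $X_j$ acting as $T_{v,i}$.
\item There is a $G$-equivariant $A_r\otimes Z$-linear map $\I\to\U$ whose restriction to $\U$ is multiplication by $D$.
\end{enumerate}
\end{prop}

In the following lemma, free modules may have infinite rank.

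\begin{lem}\label{lem:alg}
Let $B$ be an Artinian local ring and $M$ a free $B$-module.
\begin{enumerate}
\item If a finite group $H$ acts on $M$ and $M/\m_BM$ is free over $(B/\m_B)[H]$, then $M$ is free over $B[H]$.
\item Let $\omega\in\End_B(M)$ satisfy $\omega^2=m\omega$ with $m\in B$. Suppose that $\coker\omega$ becomes free over $B/\fa$, for an ideal $\fa$ with $\fa^r=0$. Then it becomes free over $B/\fb$, for an ideal $\fb$ with $m^r\fb=0$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), lift a basis and use the nilpotence of $\m_B$. For (2), lifting bases gives decompositions $M=M_1\oplus M_2=M_1'\oplus M_2'$ into free modules such that $\omega$ maps $M_1$ isomorphically to $M_1'$ and maps $M_2$ into $\m_BM_2'$. Let $\fb$ be generated by the matrix entries of $\omega:M_2\to M_2'$. The cokernel becomes free over a quotient of $B$ exactly when $\fb$ vanishes in that quotient, so $\fb\subset\fa$.

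If $x\in M_2$, then $\omega x\in\fb M$, so the $M_2'$-component of $\omega^2x$ lies in $\fb^2M_2'$. This component is $m\omega x$. Hence $m\fb\subset\fb^2$, and $m^r\fb\subset\fb^{r+1}=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:U}]
Let $B=\OO[a_0,\dots,a_{n-1}]/(p^r(n!)^r,\fa^r)$. The group $1+\fa B[X_1^{\pm1},\dots,X_n^{\pm1}]$ has finite exponent $p^b$. Assume that $p^b$ divides $q-1$ and that $(q-1)/p^b=0$ in $B$. Then $P(X_i)^{q-1}=1$, so the twisted action of $T_n(k_v)$ on $B[G/\Iw_{v,1}]$ is defined. Modulo $\fa$ it is the usual free action. By Lemma \ref{lem:alg}(1) the module of coinvariants $\I_B$ is free over $B$, and $\I_B/\fa\I_B=(B/\fa)[G/\Iw_v]$.

By \eqref{eq:hecke}, the map $T_w\mapsto w$ is an isomorphism of algebras
\[(\mathcal H\otimes B)/(c_{ij})\cong B[\Xi\rtimes S_n]/(c_{ij}),\]
and it identifies the Bernstein homomorphism with the inclusion of $\Xi$. The ideal of $B[\Xi]$ generated by the $t_i-P(X_i)$ is stable under $S_n$. It contains the $c_{ij}$, because $y^{p^b}=1$ implies $\sum_{m=0}^{q-2}y^m=\frac{q-1}{p^b}\sum_{m=0}^{p^b-1}y^m$. Consequently $S_n$ acts on $\I_B$, commuting with $G$ and permuting the $X_i$.

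Let $\omega=\sum_{w\in S_n}w$, so that $\omega^2=n!\,\omega$. Modulo $\fa$ this is the operator $\sum_wT_w$, which is the composite
\[(B/\fa)[G/\Iw_v]\twoheadrightarrow(B/\fa)[G/K]\hookrightarrow(B/\fa)[G/\Iw_v]\]
of projection and summation over fibres. Its cokernel is free. An element of $B$ killed by $(n!)^r$ lies in $p^rB$. So Lemma \ref{lem:alg}(2) shows that $\omega$ has free cokernel on $\I=\I_B\otimes_BA_r$.

Define $\U=\I\omega$. It is a free $A_r$-direct summand of $\I$, and its formation commutes with base change. This gives (1) and (2), the last assertion of (2) being the compatibility of the Bernstein and Satake isomorphisms. For (3), put $z=X_1^{n-1}X_2^{n-2}\cdots X_{n-1}\prod_{i<j}(X_i-X_j)$, so that $\sum_ww(z)=D$. Elements of $\U$ are fixed by $S_n$, so the map $x\mapsto xz\omega$ restricts to $D$ on $\U$.
\end{proof}

\section{Setup}\label{sec:setup}

Until \S\ref{sec:end}, $F$ is an imaginary CM field with $d=[F^+:\Q]>1$. We assume that $p$, and each prime ramified in $F$, splits in some imaginary quadratic subfield of $F$. We fix $\rb:G_F\to\GL_n(k)$, absolutely irreducible on $G_{F_\infty}$. Let $\mu$ be the group of $p$-power roots of unity in $F$, viewed as scalar matrices, and let $l_0=nd-1$.

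Let $X=\GL_n(F\otimes\mathbf R)/K_\infty\mathbf R_{>0}$, with $K_\infty$ maximal compact. For a good subgroup $K$, meaning a neat open subgroup $\prod_vK_v$ of $\GL_n(\widehat\OO_F)$, put
\[X_K=\GL_n(F)\backslash(X\times\GL_n(\A_F^\infty)/K).\]
We write $\m$ for the maximal ideal of the spherical Hecke algebra defined by $\rb$. Every mod $p$ system of eigenvalues in the cohomology of $X_K$ has an associated Galois representation (\cite{Sch15}, \cite[Theorem 2.3.5]{ACC}). So localization at $\m$ is unaffected by omitting finitely many further Hecke operators.

If $K_v=\Iw_{v,1}$ and $v\nmid p$, let $t_{v,i}(x)$ be the Bernstein operator of the matrix $\diag(1,\dots,x,\dots,1)$, with $x\in F_v^\times$ in position $i$, normalized as in \cite[\S2.2]{ACC}. If $q_v=1$ in the coefficient ring, it is the operator of \S\ref{sec:local}. The following is \cite[Theorem 3.1.1]{ACC}; see also \cite{Hev}.

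\begin{thm}\label{thm:away}
Let $R'$ be a finite set of places prime to $p$, whose residue characteristics split in imaginary quadratic subfields of $F$, and let $S'=S_p\cup R'$. Let $K$ be good, maximal outside $S'$, with $K_v=\Iw_{v,1}$ for $v\in R'$. Let $B$ be the algebra of endomorphisms of $H^*(X_K,\V_\lambda/p^r)_\m$ generated by $\TT^{S'}$ and the $t_{v,i}(x)$, $v\in R'$. There are an ideal $J\subset B$, nilpotent of order bounded in terms of $n$ and $d$, and a representation $\varrho:G_{F,S'}\to\GL_n(B/J)$ such that
\begin{align}
\det(Y-\varrho(\Frob_v))&=H_v(Y)&&(v\notin S'),\label{eq:frob}\\
\det(Y-\varrho(\sigma))&=\prod_i\bigl(Y-t_{v,i}(\Art_{F_v}^{-1}\sigma)\bigr)&&(v\in R',\ \sigma\in W_{F_v}).\label{eq:tame}
\end{align}
\end{thm}

We shall use the following \emph{descent principle}. Since $\rb$ is absolutely irreducible, a matrix identity $M=0$ for a lift $\varrho$ is equivalent to the identities $\tr(\varrho(g)M)=0$, $g\in G_F$. Suppose that $\varrho$ satisfies \eqref{eq:frob} and further identities between matrices or characteristic polynomials, and that all the coefficients in these identities lie in a closed subring. Then a lift with the same properties exists over that subring, by Chebotarev's theorem and \cite[Theorem 2.22]{Che}.

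Fix a free resolution $L_\bullet$ of $\OO$ over $\OO[\GL_n(F)/\mu]$. For an $\OO[\GL_n(\A_F^\infty)]$-module $\W$ on which $\mu$ acts trivially, put
\[C(\W)=L_\bullet\otimes_{\OO[\GL_n(F)/\mu]}\W.\]
Endomorphisms of $\W$, in particular Hecke operators, act on this complex. As $X$ is contractible, $C(\OO[\GL_n(\A_F^\infty)/K\mu])$ computes $H_*(X_K,\OO)$ when $K$ is good. Other levels are handled by the next result.

\begin{prop}\label{prop:perfect}
Let $S\supset S_p$ be finite, with $\rb$ unramified outside $S$. Let $K=\prod K_v\subset\GL_n(\widehat\OO_F)$ be an open subgroup containing $\mu$, with $K_v=\Iw_v$ for some $v\nmid p$. Let $K'\subset K$ be a good normal subgroup, maximal outside $S$. Then $R\Gamma(X_{K'},k)_\m$ is a perfect complex of $k[K/K'\mu]$-modules. In particular, $C(k[\GL_n(\A_F^\infty)/K])_\m$ has homology of finite total dimension.
\end{prop}
\begin{proof}
Write $Y=X_{K'}$, and suppose that the complex is not perfect. Let $H\subset K/K'\mu$ be a minimal subgroup over which it is not perfect. By Chouinard's theorem \cite{Cho}, $H$ is a nontrivial elementary abelian $p$-group. The equivariant cohomology $H^i_H(Y,k)_\m$ is then nonzero for infinitely many $i$. For a nonzero character $x:H\to\F_p$ the complex is perfect over $\ker x$, so the Bockstein of $x$ acts bijectively in large degrees. If $\beta$ is the product of these Bocksteins, it follows that $H^*_H(Y,k)_\m[\beta^{-1}]\ne0$.

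The localization theorem \cite[\S4]{Qui} gives
\[H^*_H(Y,k)[\beta^{-1}]\cong H^*(H,k)[\beta^{-1}]\otimes_kH^*(Y^H,k).\]
It applies equally to the Hecke correspondences outside $S$. So this isomorphism is Hecke equivariant, if on the right each correspondence is replaced by its $H$-fixed locus (compare \cite{TV}). Thus $\m$ occurs in the finite-dimensional space $H^*(Y^H,k)$.

Let $\til H\subset K/K'$ be the preimage of $H$. If $(x,gK')$ represents a point of $Y^H$, then for $h\in\til H$ there is a unique $j(h)\in\GL_n(F)$ with $j(h)x=x$ and $j(h)gK'=ghK'$. The map $j$ is an injective homomorphism, and is the identity on $\mu$. Its image is a finite $p$-group conjugate into $\Iw_v$, so is abelian. It is strictly larger than $\mu$, so is not scalar. The $F$-algebra it generates is therefore a product of fields $F_i\subset F_\infty$ with $\sum_i[F_i:F]\geq2$. The centralizer of $j$ has the form $Z_j=\prod_i\mathrm{Res}_{F_i/F}\GL_{n_i}$. We obtain
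\[Y^H=\coprod_jZ_j(F)\backslash(X^j\times\Theta_j),\qquad\Theta_j=\{gK':j(h)gK'=ghK'\text{ for all }h\},\]
where $j$ runs over conjugacy classes and the fixed set $X^j$ is contractible.

For $v\notin S$, the factor of $\Theta_j$ at $v$ is the set of lattices in $F_v^n$ stable under the maximal order of $\prod_iF_i\otimes_FF_v$. So $H^*(Y^H,k)$ is a sum of cohomology groups of arithmetic quotients of the $Z_j$, of level maximal outside $S$. The fixed locus of $T_{v,i}$ acts by summing over the stable sublattices of the appropriate type.

Fix a $j$ which contributes to $\m$, and let $F'$ be the compositum of the $F_i$. It contains $\zeta_p$. If $v\notin S$ splits completely in $F'$, then $q_v\equiv1\pmod p$, and the above description shows that $H_v(Y)$ acts as $\prod_i\prod_{w\mid v}H_w(Y)$, where $w$ runs over places of $F_i$. By Hochschild--Serre, K\"unneth and \cite[Theorem 2.3.5]{ACC} for the CM fields $F_i$, there are representations $\ov\sigma_i:G_{F_i}\to\GL_{n_i}(\ov k)$ such that $\rb$ and $\bigoplus_i\mathrm{Ind}_{F_i}^F\ov\sigma_i$ have the same characteristic polynomials on $G_{F'}$. Then $\rb|_{G_{F'}}$ has at least $\sum_i[F_i:F]$ constituents, which is a contradiction.
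\end{proof}

\section{Boundary cohomology}\label{sec:boundary}

In this section we prove a form of local-global compatibility at $p$ with no genericity assumption. If $\rb$ is decomposed generic, \cite[Theorem 5.5.1]{ACC} can be used in its place.

Fix a prime $l\ne p$ which splits completely in $F$ and above which $\rb$ is unramified. All levels will be maximal above $l$. If $\alpha_{v,1},\dots,\alpha_{v,n}$ denote the roots of $H_v(Y)$, then
\[e_l=\prod_{v\mid l}\prod_{i\neq j}(\alpha_{v,i}-l\alpha_{v,j})\]
is a spherical Hecke operator. Let $\til G$ be the quasi-split unitary group in $2n$ variables for $F/F^+$. Its locally symmetric spaces $\til X_{\til K}$ have complex dimension $\til d=n^2d$. We have $\til G(F^+\otimes\Q_l)=\prod_{\ov v\mid l}\GL_{2n}(\Q_l)$, and in terms of Satake parameters we put $\til e_l=\prod_{\ov v\mid l}\prod_{i\neq j}(X_{\ov v,i}/X_{\ov v,j}-l)$.

\begin{prop}\label{prop:vanish}
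There is an integer $\kappa$, depending only on $n$, $F$, $p$ and $l$, such that $\til e_l^{\,\kappa}$ kills $H^i(\til X_{\til K},\V_{\til\lambda}/p^m)$ for $i<\til d$ and $H^i_c(\til X_{\til K},\V_{\til\lambda}/p^m)$ for $i>\til d$. Here $\til K$ is any good subgroup which is hyperspecial above $l$, and $\til\lambda$ and $m$ are arbitrary.
\end{prop}
\begin{proof}
By Poincar\'e duality, under which $\til e_l$ is self-adjoint, it suffices to treat $H^i$ for $i<\til d$. The Hochschild--Serre spectral sequence allows us to shrink $\til K$ away from $l$, at the cost of multiplying $\kappa$ by $\til d$. So we may assume that the coefficients are $\Z/p^m$, and replace $\til X_{\til K}$ by a Shimura variety $\mathrm{Sh}$ for the similitude group in which it is open and closed \cite[\S2.1]{CS}.

The vanishing theorem of \cite[\S2.2]{AHTW1} gives $a$ and $b$, independent of $m$ and of the level, such that $p^a\til e_l^{\,b}$ kills $H^i(\mathrm{Sh},\Z/p^m)$ for $i<\til d$. Suppose that $\til e_l^{\,c}$ kills $H^i(\mathrm{Sh},\F_p)$ for $i<\til d$. The group $H^i(\mathrm{Sh},\Q_p/\Z_p)[p^a]$ is a quotient of $H^i(\mathrm{Sh},\Z/p^a)$. Hence $\til e_l^{\,b+ac}$ kills $H^i(\mathrm{Sh},\Q_p/\Z_p)$, and its square kills $H^i(\mathrm{Sh},\Z/p^m)$. By duality again, it remains to find $c$, independent of the level, such that $\til e_l^{\,c}$ kills $H^i_c(\mathrm{Sh},\ov\F_p)$ for $i>\til d$.

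As in \cite[\S2]{AHTW1}, we use Mantovan's formula in the form proved in \cite{HL}. At infinite level at $l$, the compactly supported cohomology has a finite equivariant filtration indexed by the Newton strata $\nu$. Up to shift and twist, its graded pieces are
\[R\Gamma_c(\mathcal M_{\nu,\infty},\ov\F_p)\otimes^{\mathbf L}_{J_\nu(\Q_l)}V_\nu.\]
Here $\mathcal M_{\nu,\infty}$ is the local Shimura variety, and $V_\nu$ is the partially compactly supported cohomology of the Igusa variety. For the ordinary stratum the graded piece is the parabolic induction of a twist of $V_\nu$. It lies in degrees $\le\til d$, by Artin vanishing on the affine partial minimal compactification of the Igusa variety.

Take derived coinvariants under the hyperspecial subgroup at $l$. This gives a Hecke equivariant filtration of $R\Gamma_c(\mathrm{Sh},\ov\F_p)$. Coinvariants are right exact, so the ordinary piece remains in degrees $\leq\til d$. In the other pieces, $\mathcal M_{\nu,\infty}$ is replaced by the space $\mathcal M_\nu$ of hyperspecial level. For these $\nu$ the group $J_\nu$ is not quasi-split. By \cite[Theorem 1.1]{Kos}, the localization of $H^j_c(\mathcal M_\nu,\F_p)$ at any maximal ideal of the Hecke algebra not containing $\til e_l$ is zero. So each element of $H^j_c(\mathcal M_\nu,\F_p)$ is killed by a power of $\til e_l$.

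These groups are finitely generated over $\F_p[J_\nu(\Q_l)]$ \cite[\S IX.3]{FS}, and vanish for almost all $j$. As $\til e_l$ commutes with $J_\nu(\Q_l)$, a single power of it kills them all. They do not depend on the level away from $l$. Filtering $R\Gamma_c(\mathcal M_\nu,\ov\F_p)$ by its truncations now gives the required $c$.
\end{proof}

Suppose that $K_v=\Iw_v(c,c)$ for $v\mid p$, with $c\geq1$. Then $T_n(F_v)$ acts on the ordinary part of the cohomology of $X_K$ by operators $\langle t\rangle$, which are products of diamond operators and of the $U_{v,i}^{\pm1}$. Define characters of $G_{F_v}$, with values in the Hecke algebra, by
\[\chi_{v,i}(\Art_{F_v}x)=\epsilon^{1-i}(\Art_{F_v}x)\,\langle\diag(1,\dots,x,\dots,1)\rangle.\]

\begin{thm}\label{thm:ord}
There is an integer $\delta$, depending only on $n$, $F$, $p$ and $l$, with the following property. Let $K$ be as in Theorem \ref{thm:away}, with $K_v=\Iw_v(c,c)$ for $v\mid p$. Let $B$ be the algebra of endomorphisms of $H^*(X_K,\OO/p^r)^{\mathrm{ord}}_\m$ generated by $\TT^{S'\cup S'^c}$ and the $\langle t\rangle$. There are an ideal $J\subset B$ with $(e_lJ)^\delta=0$ and a representation $\varrho:G_F\to\GL_n(B/J)$, satisfying \eqref{eq:frob} outside $S'\cup S'^c$, such that for $v\mid p$ and $g,g_1,\dots,g_n\in G_{F_v}$,
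\begin{equation}\label{eq:ord}
\begin{gathered}
\det(Y-\varrho(g))=\prod_i(Y-\chi_{v,i}(g)),\\
(\varrho(g_1)-\chi_{v,1}(g_1))\cdots(\varrho(g_n)-\chi_{v,n}(g_n))=0.
\end{gathered}
\end{equation}
\end{thm}
\begin{proof}
Say that a Hecke module has exponent $\delta$ if the conclusion holds for the Hecke algebra acting faithfully on it. (In weight $\lambda$ one uses the characters $\chi_{\lambda,v,i}$ of \cite[\S5.1]{ACC}.) The property passes to subquotients. It is preserved by twisting, which multiplies $e_l$ by a unit. An extension of modules of exponents $\delta'$ and $\delta''$ has exponent $\delta'+\delta''$: intersect the preimages of the two ideals and use the descent principle.

For decomposed generic $\rb$, the theorem is proved with $1$ in place of $e_l$ in \cite[\S\S5.4--5.5]{ACC}. That proof has four steps.

(i) Change of level, independence of weight and the action of the centre reduce the statement, through a bounded number of the above operations, to modules $M=H^j(X_K,\V_\lambda)_\m^{\mathrm{ord}}$ for certain pairs $(j,\lambda)$. One is free to twist $\m$ by a character of finite order.

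(ii) For each of these pairs there is a CTG weight $\til\lambda$ such that the ordinary Hecke algebra $\til\TT$ of $\til G$, acting on $M$ by a Satake map $\mathcal S$, acts through its image in the endomorphisms of $H^{\til d}(\partial\til X_{\til K},\V_{\til\lambda})^{\mathrm{ord}}_{\til\m}$. Here $\til\m=\mathcal S^{-1}(\m)$. See \cite[Theorem 5.4.1]{ACC}.

(iii) Let $I\subset\til\TT$ be the annihilator of $H^{\til d}(\til X_{\til K},\V_{\til\lambda})^{\mathrm{ord}}_{\til\m}[1/p]$. This space is cuspidal \cite[Theorem 2.4.11]{ACC}, so $\til\TT/I$ carries a $2n$-dimensional determinant satisfying the analogue of \eqref{eq:ord}. Choose the twist so that, at each place above $p$, the residual constituents and characters belonging to $\varrho$ are distinct from those belonging to $\varrho^{c,\vee}\epsilon^{1-2n}$. Then \eqref{eq:ord} follows in the Hecke algebra of $M$, modulo $\mathcal S(I)$ and a nilpotent ideal of bounded order. See the proofs of \cite[Theorem 5.4.3, Proposition 5.4.18]{ACC}.

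(iv) The vanishing theorem of \cite{CS} gives $\mathcal S(I)M=0$.

Genericity enters only in (iv), which we replace as follows. In the exact sequence
\[H^{\til d}(\til X_{\til K},\V_{\til\lambda})\to H^{\til d}(\partial\til X_{\til K},\V_{\til\lambda})\to H_c^{\til d+1}(\til X_{\til K},\V_{\til\lambda}),\]
Proposition \ref{prop:vanish} shows that $\til e_l^{\,\kappa}$ kills the last term and the torsion in the first. By (ii), $\mathcal S(\til e_l)^{2\kappa}\mathcal S(I)M=0$.

For $v\mid l$, the map $\mathcal S$ takes the Satake parameters of $\til G$ to the $\alpha_{v,i}$ and the $l^{2n-1}\alpha_{v^c,j}^{-1}$, up to a common unit. So $\mathcal S(\til e_l)$ is a unit times $e_l$ times factors which involve one parameter of each kind. By Grunwald--Wang we can twist by a character of large prime order, unramified above $lp$, which is nontrivial at exactly one place of each conjugate pair above $lp$. This achieves the separation in (iii), and it makes the mixed factors units at $\m$. Then $e_l^{2\kappa}\mathcal S(I)M=0$. By (iii) the module $M$ has bounded exponent, and (i) gives the theorem.
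\end{proof}

\section{Galois deformation theory}\label{sec:galois}

Fix $s$ with $p^s\ge n$, and a finite set $S=S_p\sqcup R$ disjoint from $S_l$. We add the following assumptions.
\begin{enumerate}
\item[(A1)] $\rb$ is unramified outside $S$ and trivial on $G_{F_v}$ for $v\in S$.
\item[(A2)] Each $v\in R$ has $q_v\equiv1\pmod{p^s|\mu|}$, and its residue characteristic splits in an imaginary quadratic subfield of $F$. At least two residue characteristics occur in $R$.
\item[(A3)] For $v\mid p$, we have $\zeta_p\in F_v$ and $d_v=[F_v:\Q_p]>n^2$, and $\epsilon\circ\Art_{F_v}$ is trivial on the roots of unity of $F_v$.
\item[(A4)] $\Gal(F_\infty/F)$ is procyclic.
\end{enumerate}
Let $\Omega\cong\Z_p^{2nd}$ be the quotient of $\prod_{v\mid p}T_n(\OO_{F_v})$ by its torsion subgroup, and put $\Lambda=\OO[[\Omega]]$. Let $\Delta=\prod_{v\in R}T_n(k_v)/T_n(k_v)^{p^s}$. The image of $\mu$ in $\Omega\times\Delta$ is trivial. Fix a character $\xi:\Delta\to\OO^\times$ whose $n$ components at each $v\in R$ are pairwise distinct.

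\subsection{Local rings}
Let $R_v^\square$ be the universal lifting ring at $v$. For $v\in R$, let $R_v$ be the quotient of $R_v^\square[T_n(k_v)/T_n(k_v)^{p^s}]$ by the relations \eqref{eq:tame} for $\sigma\in I_{F_v}$.

For $v\mid p$, let $\Lambda_v'$ classify $n$-tuples $(\chi_{v,i})$ of residually trivial characters of $G_{F_v}$ which are trivial on the image of the roots of unity under $\Art_{F_v}$. It is a power series ring over $\OO$ in $n(d_v+1)$ variables. Let $\mathcal G$ be the projective $R_v^\square\widehat\otimes\Lambda_v'$-scheme of stable full flags with graded characters $\chi_{v,1},\dots,\chi_{v,n}$. Let $\Spec R_v$ be its scheme-theoretic image.

Then $R_S=\widehat\bigotimes_{v\in S}R_v$ is a $\Lambda[\Delta]$-algebra, the $\Lambda$-structure being given by the formula which defines $\chi_{v,i}$ in \S\ref{sec:boundary}. A superscript $1$ or $\xi$ will denote base change along that character of $\Delta$.

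\begin{lem}\label{lem:loc}
The rings $R_S^1$ and $R_S^\xi$ are equidimensional of dimension $1+n^2|S|+dn(n+1)$, and their minimal primes have characteristic $0$. The ring $R_S^\xi$ has only one minimal prime. Each minimal prime $\eta$ of $R_S^1/\varpi=R_S^\xi/\varpi$ contains only one minimal prime of $R^1_S$, and lies over the generic point of $\Spec\Lambda_v'/\varpi$ for each $v\mid p$.
\end{lem}
\begin{proof}
For $v\in R$ the corresponding assertions, with dimension $1+n^2$, are \cite[Proposition 3.1]{Tay}. The restriction $p>n$ made there is unnecessary; see \cite[\S3]{Tho12} and, for $p=2$, \cite[\S5]{BCGP}. For $v\mid p$ the diagonal representations show that $\Spec R_v\to\Spec\Lambda'_v$ is surjective. By \cite[Lemma 3.3]{BLGHT}, it is enough to show, for every $E$, that $R_v$ is a domain, flat over $\OO$ of relative dimension $n^2+d_vn(n+1)/2$, with irreducible special fibre. We recall the argument of \cite[\S3]{Tho15}, to make clear that it applies to all $p$.

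Put $m=n(n-1)/2$. After extending $k$, the completed local ring of $\mathcal G$ at a closed point is a power series ring in $m$ variables over the ring $R'$ of upper triangular lifts with diagonal in $\Lambda_v'$. The maximal pro-$p$ quotient of $G_{F_v}$ has $d_v+2$ generators and one relation. So $R'$ is defined by $m$ equations in a power series ring over $\Lambda_v'$ in $(d_v+2)m$ variables. By local duality, the Jacobian of these equations has rank $m$ wherever $\chi_{v,i}/\chi_{v,j}\neq\epsilon$ for all $i<j$. In the special fibre of the ambient space, the complement of this locus has codimension $d_v+1\geq m+2$.

It follows that $R'$ is a complete intersection, flat over $\OO$, and that $R'/\varpi$ and $R'$ are normal. The closed fibre of $\mathcal G$ is the flag variety, which is connected. Hence $\mathcal G$ and $\mathcal G\otimes k$ are integral. Finally, $\mathcal G\to\Spec R_v$ is injective on geometric points over the dense open set where the characters are distinct. So $R_v$ has relative dimension $n(d_v+1)+(d_v+2)m$, as claimed.
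\end{proof}

\subsection{Taylor--Wiles data}
Fix a nonprincipal ultrafilter on the positive integers. Limits, and the phrase ``almost all $N$'', refer to it. Call a place $v$ \emph{auxiliary} if it is unramified and of degree one over $\Q$, and lies outside $S\cup S^c\cup S_l$. Its residue characteristic then splits in every quadratic subfield of $F$. We equip such a place with a Frobenius lift $\varphi_v$ and a lift $\sigma_v$ of a generator of tame inertia. In \S\ref{sec:local} we take $\varpi_v$ and $u$ to be given by their images under $\Art_{F_v}^{-1}$.

\begin{defn}
A \emph{Taylor--Wiles datum} is a finite set $Q$ of sequences $v=(v_N)_{N\geq1}$ of auxiliary places, such that $q_{v_N}\equiv1\pmod{p^N}$ and the places in $Q_N=(v_N)_{v\in Q}$ are distinct. Put
\[\Gamma=\prod_NG_F,\qquad\Gamma_0=\prod_NG_{F(\zeta_{p^N})}.\]
Each $v\in Q$ gives elements $\varphi_v,\sigma_v\in\Gamma_0$. Let $B$ be a complete Noetherian local $\OO$-algebra with residue field $k$. A \emph{$Q$-lift} is a homomorphism $\varrho:\Gamma\to\GL_n(B)$ which, modulo each power $\m_B^j$, has the form $(g_N)\mapsto\lim_N\varrho_{j,N}(g_N)$ for continuous lifts $\varrho_{j,N}:G_{F,S\cup Q_N}\to\GL_n(B/\m_B^j)$ of $\rb$. If $B$ is a domain, we call $\varrho$ \emph{large} if every coset of a finite index subgroup of $\Gamma_0$ contains an element with separable image.
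\end{defn}

For a fixed place $v$ we embed $G_{F_v}$ diagonally in $\Gamma$. This group is topologically finitely generated, so a $Q$-lift is continuous on it.

Let $Q'\subset Q$ be Taylor--Wiles data, and put $\Sigma=S\cup S_l\cup Q'$. For $v\in Q$, let $P_v(X)=1+\sum_ja_{v,j}X^j$. Let $R^{\mathrm{loc}}$ be the power series ring over $R_S$ in the $a_{v,j}$ for $v\in Q'$, and in the $n^2$ coordinates of a universal matrix $\Phi_v$ lifting $\rb(\varphi_v)$ for each $v\in S_l\cup Q'$. Consider tuples consisting of a $Q$-lift $\varrho$ to $B$, framings $\beta_v\in1+M_n(\m_B)$ for $v\in\Sigma$, a local homomorphism $R^{\mathrm{loc}}\to B$, and elements $a_{v,j}\in\m_B$ for $v\in Q-Q'$, such that:
\begin{itemize}
\item for $v\in S$, the lift $\beta_v^{-1}\varrho\beta_v|_{G_{F_v}}$ is the one given by $R_v\to B$;
\item for $v\in S_l\cup Q'$, we have $\beta_v^{-1}\varrho(\varphi_v)\beta_v=\Phi_v$;
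\item for $v\in Q$, we have $\varrho(\sigma_v)=P_v(\varrho(\varphi_v))$.
\end{itemize}
We identify $(\varrho,\beta_v)$ with $(\gamma\varrho\gamma^{-1},\gamma\beta_v)$ for $\gamma\in1+M_n(\m_B)$. The same problem for a single $N$ is represented by a ring $R_N$, of embedding dimension bounded independently of $N$. So our problem is represented by $R_{Q,Q'}=\varprojlim_j\lim_NR_N/\m_{R_N}^j$.

\begin{prop}\label{prop:TW}
Let $Q'$ be a Taylor--Wiles datum and $\varrho$ a large $Q'$-lift. There is a Taylor--Wiles datum $Q\supset Q'$ such that $\varrho(\varphi_v)$ is separable for all $v\in Q-Q'$, and such that $R_{Q,Q'}$ is a quotient of the $R^{\mathrm{loc}}$-algebra
\[R_\infty=R^{\mathrm{loc}}[[x_1,\dots,x_g]],\qquad g=n|Q-Q'|-n^2d.\]
\end{prop}
\begin{proof}
We first compute, for any $Q\supset Q'$, the tangent space of $R_N$ relative to $R^{\mathrm{loc}}$. Write $\ad=\ad\rb$ and $h^0_v=\dim H^0(F_v,\ad)$. Put $\mathcal L_v=0$ for $v\in\Sigma_N$. For $v\in Q_N-Q'_N$, let $\mathcal L_v\subset H^1(F_v,\ad)$ consist of the classes $c$ with $c(\sigma_v)\in k[\rb(\varphi_v)]$. If $m_v$ is the dimension of this algebra, then $\dim\mathcal L_v=h^0_v+m_v$.

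A tangent vector gives a class in the Selmer group $H^1_{\mathcal L}$. The choices of the $a_{v,j}$ contribute $n-m_v$ further dimensions for each $v\in Q_N-Q'_N$, and the framings contribute $\sum_{v\in\Sigma_N}h^0_v-1$. The Greenberg--Wiles formula reads
\[h^1_{\mathcal L}-h^1_{\mathcal L^\perp}=1-h^0(F,\ad(1))-\sum_{v\in\Sigma_N}h^0_v+\sum_{v\in Q_N-Q'_N}m_v-n^2d.\]
So the relative tangent space has dimension
\[h^1_{\mathcal L^\perp}-h^0(F,\ad(1))+n|Q-Q'|-n^2d.\]
By local duality, $H^1_{\mathcal L^\perp}$ consists of the $\psi\in H^1(G_{F,\Sigma_N},\ad(1))$ such that
\begin{equation}\label{eq:dual}
\tr\bigl(\psi(\varphi_v)\rb(\varphi_v)^j\bigr)=0\qquad(j\geq0,\ v\in Q_N-Q'_N).
\end{equation}
The classes which vanish on $G_{F_\infty}$ form the group $H^1(\Gal(F_\infty/F),k(1))$. By (A4) its dimension is at most $h^0(F,\ad(1))$. So it suffices to arrange, for almost all $N$, that $H^1_{\mathcal L^\perp}$ restricts to zero on $G_{F_\infty}$.

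Start with $Q=Q'$. Suppose that for almost all $N$ there is a cocycle $\psi_N$, representing a class in $H^1_{\mathcal L^\perp}$, which is not a coboundary on $G_{F_\infty}$. Then $(1+z\psi_N)\rb$ is a nontrivial deformation of $\rb|_{G_{F_\infty}}$ to $k[z]/(z^2)$. A deformation of an absolutely irreducible representation is determined by its trace \cite[Th\'eor\`eme 1]{Car}. Hence there is $g_N\in G_{F_\infty}$ with
\[\tr(\psi_N(g_N)\rb(g_N))\neq0.\]
This inequality persists, for almost all $N$, if we multiply $g=(g_N)$ by an element of the kernel of $\lim_N(1+z\psi_N)\rb$ on $\Gamma_0$. That kernel has finite index, so we may assume that $g\in\Gamma_0$ and that $\varrho(g)$ is separable.

By Chebotarev's theorem, choose a new auxiliary place $v_N$ such that $\varphi_{v_N}$ and $g_N$ have the same image in $\Gal(F(\zeta_{p^N})/F)$, under $\psi_N$, and under $\varrho_{j,N}$ for all $j\leq N$. Then $\varrho(\varphi_v)=\varrho(g)$. By \eqref{eq:dual}, adding $v$ to $Q$ lowers $h^1_{\mathcal L^\perp}$ for almost all $N$. The initial dimensions are bounded in $N$, so the process stops.
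\end{proof}

\section{Representations into Hecke algebras}\label{sec:hecke}

\subsection{Finite level}
Fix $r\geq1$. In this subsection $Q$ is a finite set of auxiliary places. We assume that each $q_v-1$ is so divisible by $p$ that Proposition \ref{prop:U} applies and $P(X)^{(q_v-1)/|\mu|}=1$ in $A_r[X]$. Let $A_Q$, $Z_Q$, $\I_Q$ and $\U_Q$ be the tensor products over $v\in Q$ of the objects $A_r$, $Z$, $\I$ and $\U$ of \S\ref{sec:local}, and let $D_Q=\prod_vD_v$. For $Q=\emptyset$ we take $A_Q=\I_Q=\U_Q=\OO/p^r$. The group $\mu$ acts trivially on $\I_Q$.

Let $\Omega_r$ be the largest common quotient of $\Omega$ and $\prod_{v\mid p}T_n(\OO_{F_v}/\varpi_v^r)$. Let $K(r)$ be maximal outside $S$, and equal at $S$ to the kernel of
\[\prod_{v\mid p}\Iw_v(0,r)\times\prod_{v\in R}\Iw_v\to\Omega_r\times\Delta.\]
It contains $\mu$. From now on we include the elements $U_{v,i}-1$, $v\mid p$, in $\m$, so that localizing at $\m$ includes passing to ordinary parts. Define
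\[C_{Q,r}=C\bigl(\OO[\GL_n(\A_F^{\infty,Q})/K(r)^Q]\otimes\U_Q\bigr)_\m.\]
This is a complex of flat modules over the Artinian local ring $\Lambda_{Q,r}=A_Q[\Omega_r\times\Delta]$.

By Proposition \ref{prop:U}(2), its reduction modulo the maximal ideal is the complex $C(k[\GL_n(\A_F^\infty)/K])_\m$, where $K$ is $\Iw_v(0,r)$ above $p$, Iwahori at $R$, and maximal everywhere else, including at $Q$. The homology of this complex is independent of $Q$. It is independent of $r$ by Hida theory \cite[\S5.2]{ACC}, and of finite total dimension by Proposition \ref{prop:perfect}. So \emph{$C_{Q,r}$ is homotopy equivalent to a minimal bounded complex of finite free modules, whose ranks are independent of $Q$ and $r$.} We assume that these complexes are nonzero.

Let $T_{Q,r}$ be the $\Lambda_{Q,r}$-algebra of endomorphisms of $C_{Q,r}$, up to homotopy, generated by $\TT^{S\cup Q}$, the $U_{v,i}$ and $Z_Q$. It is a finite local ring with residue field $k$. For $Q'\subset Q$, Proposition \ref{prop:U}(2) gives
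\begin{equation}\label{eq:control}
C_{Q,r}/(a_{v,j}:v\in Q-Q')\simeq C_{Q',r},
\end{equation}
and so a surjection $T_{Q,r}\to T_{Q',r}$, which takes $\prod_i(Y-X_{v,i})$ to $H_v(Y)$ for $v\in Q-Q'$.

\begin{prop}\label{prop:finite}
There are an integer $\delta$, independent of $Q$ and $r$, an ideal $J\subset T_{Q,r}$ with $(e_lD_Qt)^\delta=0$ for all $t\in J$, and a lift $\varrho:G_{F,S\cup Q}\to\GL_n(T_{Q,r}/J)$ with the following properties. It satisfies \eqref{eq:frob} outside $S\cup Q$, \eqref{eq:tame} on the inertia groups at $R$, and \eqref{eq:ord} above $p$. For $v\in Q$, the characteristic polynomial of $\varrho(\varphi_v)$ is $\prod_i(Y-X_{v,i})$, and
\begin{equation}\label{eq:trace}
\tr\bigl((\varrho(\sigma_v)-P_v(\varrho(\varphi_v)))\,\varrho(\varphi_v)^j\bigr)=0\qquad(j\geq0).
\end{equation}
\end{prop}
\begin{proof}
Let $K^1\subset K^0$ be maximal outside $S\cup Q$, and given by $\Iw_{v,1}\subset\Iw_v$ at $R\cup Q$ and by $\Iw_v(r,r)\subset\Iw_v(0,r)$ above $p$. By (A2), $K^1$ is neat. Let $H$ be the kernel of $K^0/K^1\mu\to\Omega_r\times\Delta$. Let it act on $A_Q[\GL_n(\A_F^\infty)/K^1\mu]$, using the twisted action of Proposition \ref{prop:U} at $Q$. This module is free over $A_Q[H]$ by Lemma \ref{lem:alg}(1). Its module of coinvariants is $\W=\OO[\GL_n(\A_F^{\infty,Q})/K(r)^Q]\otimes\I_Q$. We get a Hecke equivariant spectral sequence, with at most $n^2d$ nonzero rows,
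\[H_i\bigl(H,H_j(X_{K^1},\OO/p^r)_\m\otimes A_Q\bigr)\Rightarrow H_{i+j}(C(\W))_\m.\]

Let $B$ be the algebra generated on $H_*(X_{K^1},\OO/p^r)_\m$ by the operators of Theorems \ref{thm:away} and \ref{thm:ord}. Homology is dual to cohomology, so these theorems give an ideal $J_1$, with $e_lJ_1$ nilpotent of bounded order, and a representation over $B/J_1$ satisfying \eqref{eq:frob}, \eqref{eq:tame} and \eqref{eq:ord}. In
\[B'=(B\otimes A_Q)/(J_1,\ h-1:h\in H)\]
we have $t_{v,i}=P_v(X_{v,i})$ for $v\in Q$. So \eqref{eq:tame}, applied to $\varphi_v$ and to $\sigma_v\varphi_v^j$, gives the required identities at $Q$ over $B'$.

Let $J_2$ be the kernel of the map to $B'$ from the abstract algebra $\Lambda_{Q,r}\otimes\TT^{S\cup Q}\otimes Z_Q[U_{v,i}]$, and let $J$ be its image in $T_{Q,r}$. The descent principle gives $\varrho$ over $T_{Q,r}/J$. If $t\in J_2$, then a bounded power of $e_lt$ kills the terms of the spectral sequence, and so a bounded power $(e_lt)^b$ kills its abutment. By Proposition \ref{prop:U}(3), the endomorphism $D_Q$ of $C_{Q,r}$ factors through $C(\W)_\m$. Hence $D_Q(e_lt)^b$ kills $H_*(C_{Q,r})$. The complex has bounded length, so a bounded power of this element is null-homotopic.
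\end{proof}

\subsection{Patching}
Now let $Q$ be a Taylor--Wiles datum, and put $\Lambda_Q=\Lambda[\Delta][[a_{v,j}:v\in Q]]$. Fix a sequence $r_N\to\infty$, independent of $Q$, growing so slowly that the previous subsection applies to $(Q_N,r_N)$ for large $N$. The rings $\Lambda_{Q_N,r_N}$ are quotients of the compact ring $\Lambda_Q$ by ideals which tend to zero.

Choose bases in minimal models of the $C_{Q_N,r_N}$. The limits of the matrices of the differentials define a bounded complex $C_Q$ of finite free $\Lambda_Q$-modules. Taking limits of endomorphisms and homotopies gives a homomorphism
\[\prod_NT_{Q_N,r_N}\to\End_{\mathbf D(\Lambda_Q)}(C_Q).\]
Its image $T_Q$ is a finite commutative local $\Lambda_Q$-algebra with residue field $k$. For any ideal $I\subset\Lambda_Q$, the support of $H_*(C_Q/IC_Q)$ is $\Spec T_Q/IT_Q$, by the Tor spectral sequence and Nakayama's lemma. In particular, for $Q'\subset Q$, the limit of \eqref{eq:control} gives a surjection $T_Q\to T_{Q'}$. It identifies $\Spec T_{Q'}$ with the closed subset of $\Spec T_Q$ where $a_{v,j}=0$ for $v\in Q-Q'$.

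For $v\mid p$ choose $\gamma_v\in G_{F_v}$ lifting $\Art_{F_v}(1+p^2)$, and put
\[\theta=\prod_{v\mid p}\prod_{i<j}(\chi_{v,i}(\gamma_v)-\chi_{v,j}(\gamma_v)),\qquad f_Q=\theta\,e_lD_Q\in T_Q.\]
Let $U_Q\subset\Spec T_Q$ be the open set where $f_Q\ne0$. Let $T_Q^\circ$ be the reduced quotient of $T_Q$ defined by the closure of $U_Q$. Given $Q'\subset Q$, a superscript $\square$ will denote the adjunction of $n^2|\Sigma|-1$ power series variables, which parametrize the framings $(\beta_v)_{v\in\Sigma}$ up to a common scalar.

\begin{prop}\label{prop:patched}
Suppose that $U_Q\neq\emptyset$. There is a $Q$-lift $\varrho_Q$ to $T^\circ_Q$, a limit of the representations of Proposition \ref{prop:finite}, which for each $Q'\subset Q$ defines a surjection of $\Lambda_Q$-algebras $R_{Q,Q'}\to T_Q^{\circ,\square}$.
\end{prop}
\begin{proof}
Let $I\subset\Lambda_Q$ be an open ideal. For almost all $N$, the reduction modulo $I$ of the $N$-th minimal model equals $C_Q/I$, and $T_{Q_N,r_N}$ and $T_Q$ have the same image in the finite ring $\End_{\mathbf D(\Lambda_Q/I)}(C_Q/I)$. The kernels of the maps from $T_Q$ to these rings tend to zero. So the map from $\prod_NT_{Q_N,r_N}$ to any Artinian quotient of $T_Q^\circ$ is a limit of surjections from the individual factors.

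Let $J_N$ be the ideals of Proposition \ref{prop:finite}. If $t\in\prod_NJ_N$, then $f_Qt$ is nilpotent in $T_Q$, so $t$ vanishes in $T_Q^\circ$. The product of the representations of Proposition \ref{prop:finite} therefore gives a $Q$-lift $\varrho_Q$, satisfying the same identities. Since $T_Q^\circ$ is reduced, the remaining local conditions can be checked at the points of $U_Q$.

Let $v\in Q$. As $q_{v_N}\to1$, the matrices $\varrho_Q(\sigma_v)$ and $\varrho_Q(\varphi_v)$ commute. At a point of $U_Q$ the second is separable, so both are diagonal in a suitable basis. Then \eqref{eq:trace} and the Vandermonde determinant give $\varrho_Q(\sigma_v)=P_v(\varrho_Q(\varphi_v))$.

Let $v\mid p$, let $W$ be the representation space at a point of $U_Q$, and let $I_i$ be the kernel of $\chi_{v,i}$ on the group algebra of $G_{F_v}$. The subspaces $W_i=I_{i+1}\cdots I_nW$ are stable, and $G_{F_v}$ acts on $W_i/W_{i-1}$ by $\chi_{v,i}$. The second relation in \eqref{eq:ord} gives $W_0=0$. The first, together with $\theta\ne0$, shows that each $W_i/W_{i-1}$ is a line. So the local lift is a point of $R_v$.

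We obtain a map $R_{Q,Q'}\to T_Q^{\circ,\square}$. It is surjective, because $T_{Q_N,r_N}/J_N$ is generated over $\Lambda_Q$ by values of the $\chi_{v,i}$ and coefficients of characteristic polynomials.
\end{proof}

Note that a point $x\in U_{Q'}$ lies in $U_Q$ exactly when $\varrho_{Q'}(\varphi_v)$ is separable at $x$ for every $v\in Q-Q'$.

\section{Proof of Theorem \ref{main1} and Theorem \ref{main2}}

\subsection{A special case}
Let $\rho$ and $\pi$ be as in Theorem \ref{main1}, with $\rho$ valued in $\GL_n(\OO)$. Let $\psi'_{v,i}$ be the characters of $G_{F_v}$, $v\mid p$, given by the weight of $\pi$ and the eigenvalues on its ordinary part. We keep the assumptions of \S\ref{sec:setup} and \S\ref{sec:galois}, and add the following.
\begin{enumerate}
\item[(A5)] $\rho$ and $\pi$ are unramified outside $S$. For $v\in S$ we have $\pi_v^{\Iw_v}\neq0$, and for $v\in R$ the group $\rho(I_{F_v})$ is unipotent.
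\item[(A6)] For $v\mid p$, the formula for $\psi_{v,i}$ in Theorem \ref{main1} holds on all of $\OO_{F_v}^\times$. The characters $\psi_{v,i}$ and $\psi'_{v,i}$ are trivial modulo $\varpi$, and trivial on the image of the roots of unity of $F_v$.
\end{enumerate}

\begin{thm}\label{thm:special}
Under these assumptions, $\rho\cong r_\iota(\Pi)$ for an $\iota$-ordinary cuspidal $\Pi$ of weight $\iota\lambda$, unramified outside $S$.
\end{thm}

The complex $C^1_\emptyset$ is the Hida complex. Let $\lambda'$ be a dominant weight such that the character $t\mapsto\prod_{\tau,i}\tau(t_i)^{-\lambda'_{\tau,n-i+1}}$ factors through $\Omega$. By control and independence of weight \cite[\S5.2]{ACC}, the homology of the corresponding specialization $C^1_\emptyset\otimes_\Lambda E$ is dual to the $\m$-part of the cohomology with coefficients $\V_{\lambda'}\otimes E$, at Iwahori level at $S$. (One deduces this from the case of neat level by taking invariants under $\prod_{v\in R}T_n(k_v)$.) By \cite[Theorem 2.4.10]{ACC}, this cohomology lies in $l_0+1$ consecutive degrees. Its systems of eigenvalues are those of the $\iota$-ordinary cuspidal representations of this weight and level which belong to $\m$.

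In particular $\pi$ defines a prime $x_\pi$ of $T_\emptyset$, and hence of every $T_Q$. We have $\theta\notin x_\pi$ because the weight of $\pi$ is dominant. We have $e_l\notin x_\pi$ because the $\pi_v$, $v\mid l$, are unramified and generic. So $x_\pi\in U_\emptyset$. Call a prime of $T_Q$ \emph{good} if it lies in $U_Q$ and is contained in $x_\pi$. A good prime has characteristic $0$ and lies over the trivial character of $\Delta$.

\begin{lem}\label{lem:CG}
Every good prime $x$ of $T_Q$ contains a good minimal prime $\p$ with
\[\dim T_Q/\p\geq1+2nd+n|Q|-l_0.\]
Suppose that $Q'\subset Q$ and $R_\infty$ are as in Proposition \ref{prop:TW}. Then the kernel of $R^1_\infty\to(T_Q/\p)^\square$ is a minimal prime, and $H_i(C_Q^1)_\p$ is nonzero for exactly one $i$.
\end{lem}
\begin{proof}
Let $\q\subset\q_\pi$ be the primes below $x\subset x_\pi$ in the regular ring $\Lambda_Q^1$, which has dimension $1+2nd+n|Q|$. The fibre of $C^1_Q$ at $\q_\pi$ has homology in $l_0+1$ consecutive degrees. So its localization at $\q$ is equivalent to a complex of free modules in those degrees. Complete at $\q$ and take the direct summand belonging to $x$.

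By \cite[Lemma 6.2]{CG}, the support of such a complex has codimension at most $l_0$, and in case of equality its homology lies in one degree. The first assertion follows. For the second, Lemma \ref{lem:loc} gives
\[\dim R^1_\infty=1+n^2|\Sigma|+nd+n|Q|=(1+2nd+n|Q|-l_0)+(n^2|\Sigma|-1).\]
Hence the kernel is minimal and the inequality is an equality. We conclude by repeating the argument with $\p$ in place of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
\emph{Step 1: a large lift in characteristic $0$.}
Let $\mathbf H\subset\mathbf G$ be the Zariski closures of the images of $G_{F_\infty}\subset G_F$ under $r_\iota(\pi)$. They are reductive, with abelian quotient. A $\mathbf G$-stable complement to $\mathrm{Lie}\,\mathbf H$ in $\mathrm{Lie}\,\mathbf G$ commutes with the irreducible group $\mathbf H$, so consists of scalars. Thus $\mathbf G^0\subset\mathbf G_m\mathbf H^0$. For $v\mid p$, every positive power of $r_\iota(\pi)(\gamma_v)$ is separable, by \eqref{eq:ord} at $x_\pi$. So $\mathbf H^0$ contains separable elements, and there is $g\in G_{F_\infty}$ with $\rb(g)=1$ and $r_\iota(\pi)(g)$ separable. We may assume that its eigenvalues lie in $E$.

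By Chebotarev's theorem, choose a Taylor--Wiles datum $Q_0$ with $l_0+1$ elements such that $r_\iota(\pi)(\varphi_{v_N})\to r_\iota(\pi)(g)$ for each $v\in Q_0$. Then $x_\pi$ is good for $Q_0$. Let $x\subset x_\pi$ be a prime given by Lemma \ref{lem:CG}, and let $\varrho_x=\varrho_{Q_0}\bmod x$.

We claim that, for some $v\in Q_0$, the eigenvalues of $\varrho_x(\sigma_v)$ are multiplicatively independent. Let $B$ be a quotient domain, of maximal dimension, of the completed local ring of $T_{Q_0}/x$ at $x_\pi$. It contains $T_{Q_0}/x$, and
\[\dim B\geq2nd+n|Q_0|-l_0.\]
By Hensel's lemma, $\varrho_x(\varphi_v)$ has eigenvalues $\alpha_{v,i}\in B$ whose differences are units. The eigenvalues of $\varrho_x(\sigma_v)$ are $y_{v,i}=P_v(\alpha_{v,i})$. By the Vandermonde determinant, the ideals $(y_{v,i}-1)_i$ and $(a_{v,j})_j$ of $B$ are equal. The residue field of $B$ has characteristic $0$, so a nontrivial relation $\prod_iy_{v,i}^{m_i}=1$ would let us omit one of the generators $y_{v,i}-1$. If there were such a relation for every $v$, then the $\m_B$-primary ideal $\q_\pi B$ would have $2nd+(n-1)|Q_0|$ generators. This contradicts $|Q_0|>l_0$, and proves the claim.

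The Zariski closure of $\varrho_x(\Gamma_0)$ therefore contains a maximal torus $\mathbf S$ of $\GL_n$. Each of its components contains an element $h$ normalizing $\mathbf S$. The general element of $h\mathbf S$ has characteristic polynomial $\prod_j(Y^{m_j}-u_j)$ with independent $u_j$, and this is separable in characteristic $0$. The image of a coset of a finite index subgroup of $\Gamma_0$ is dense in a union of components. So $\varrho_x$ is large.

\emph{Step 2: a large lift in characteristic $p$.}
Apply Proposition \ref{prop:TW} to $Q_0$ and $\varrho_x$, obtaining $Q_1\supset Q_0$ and a ring $R'_\infty$. The prime $x$ is good for $Q_1$. By Lemma \ref{lem:CG} there is a good prime $\p$ of $T_{Q_1}$ such that $(T_{Q_1}/\p)^\square$ is the quotient of $(R_\infty')^1$ by a minimal prime. Since $R'_\infty$ is a power series ring over $R_S$, that minimal prime is contained in the ideal generated by $\m_{R_S}$. We obtain a homomorphism
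\[(T_{Q_1}/\p)^\square\to B_1=R'_\infty/\m_{R_S}R'_\infty.\]
Let $\varrho_1$ be the resulting $Q_1$-lift to $B_1$, which is a power series ring over $k$.

For $v\in Q_0$ we have $\rb(\varphi_v)=1$, so $\varrho_1(\varphi_v)=\beta_v\Phi_v\beta_v^{-1}\equiv\Phi_v\pmod{\m_{B_1}^2}$. The entries of the matrices $\varrho_1(\varphi_v)-1$, $v\in Q_0$, are thus part of a regular system of parameters, and are algebraically independent over $k$. Each $\varrho_1(\varphi_v)$ generates a dense subgroup of a maximal torus, and any two of them act absolutely irreducibly. A connected irreducible subgroup of $\GL_n$ which contains a maximal torus is $\GL_n$. So $\varrho_1(\Gamma_0)$ is Zariski dense in $\GL_n$, and $\varrho_1$ is large.

\emph{Step 3: the operator $f_Q$ on the special fibre.}
Apply Proposition \ref{prop:TW} to $Q_1$ and $\varrho_1$, obtaining $Q\supset Q_1$ and a ring $R_\infty$. For $v\in Q-Q_1$, the image of $D_v$ in $B_1$ is nonzero. So $\p$ is good for $Q$, and we have surjections
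\[R_\infty\to R_{Q,Q_1}\to T_Q^{\circ,\square}.\]
We lift $f_Q$ to an element $f\in R_\infty$, one factor at a time. The element $\theta$ is already defined in $R_S$. We lift $e_l$, and $D_v$ for $v\in Q_1$, to the corresponding polynomials in the matrices $\Phi_v$. These are nonzero modulo $\m_{R_S}R_\infty$. For $v\in Q-Q_1$ we take any lift of $D_v$. The framed lift of Step 2, with arbitrary framings at $Q_1-Q_0$, gives a map $R_\infty\to T_Q^{\circ,\square}\to B_1$ which kills $\m_{R_S}$ but not $D_v$. So these lifts are also nonzero modulo $\m_{R_S}R_\infty$.

Every minimal prime $\eta$ of $R^1_\infty/\varpi$ is contained in $\m_{R_S}R_\infty$, and $\theta\notin\eta$ by Lemma \ref{lem:loc}. Hence $f\notin\eta$ for all such $\eta$.

\emph{Step 4: Ihara avoidance.}
The open set $U=\{f_Q\ne0\}$ of $\Spec T_Q^\square$ is identified with a closed subset of $\Spec R_\infty[1/f]$. Let $C^1$ and $C^\xi$ be the two specializations of $C_Q^\square$, and let $\ov C$ be their common reduction modulo $\varpi$. If $C'$ is one of these complexes and $y\in\Spec R_\infty[1/f]$, put
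\[m(C',y)=\sum_i(-1)^i\len_{(T_Q^\square)_y}H_i(C')_y\]
when $y\in U$ and the lengths are finite. Put $m(C',y)=0$ when $y\notin U$.

Let $\eta$ be a minimal prime of $R_\infty^1/\varpi$, let $\zeta\in\{1,\xi\}$, and let $\eta_\zeta$ be the unique minimal prime of $R_\infty^\zeta$ contained in $\eta$. By Step 3, neither $\eta$ nor $\eta_\zeta$ contains $f$. We claim that
\begin{equation}\label{eq:mult}
m(\ov C,\eta)=m(C^\zeta,\eta_\zeta)\cdot\len\bigl(R_\infty/(\eta_\zeta,\varpi)\bigr)_\eta.
\end{equation}
If $\eta\notin U$, then $\eta_\zeta\notin U$ and both sides vanish. Otherwise the modules $H_i(C^\zeta)_\eta$ are supported in $\{\eta,\eta_\zeta\}$. On such modules, the function $\len(M/\varpi M)-\len M[\varpi]$ is additive in exact sequences, and vanishes in finite length. So \eqref{eq:mult} follows from the long exact sequence for multiplication by $\varpi$ on $C^\zeta$.

By Lemma \ref{lem:CG}, $m(C^1,\cdot)$ is nonzero at some minimal prime of $R_\infty^1$. Every such prime has the form $\eta_1$. Applying \eqref{eq:mult} twice, we find that $m(C^\xi,\cdot)$ is nonzero at the unique minimal prime of $R^\xi_\infty$. Applying it twice more gives $m(C^1,\eta_1)\neq0$ for \emph{every} $\eta$. Thus all minimal primes of $R^1_\infty$ lie in $U$, and
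\[\Spec R_\infty^1\subset\Spec T_Q^{\circ,\square}.\]

By (A5) and (A6), the representation $\rho$ defines an $\OO$-point of $R_{Q,Q_1}$, with characters $\psi_{v,i}$, the trivial character of $\Delta$, and all $a_{v,j}=0$. This point factors through $T_Q^{\circ,\square}$. As the $a_{v,j}$ vanish, it gives a point of $\Spec T_\emptyset$. That point lies over the trivial character of $\Delta$ and over the character of $\Omega$ attached to $\lambda$. It therefore occurs in the homology of the corresponding specialization $C^1_\emptyset\otimes_\Lambda E$, and this gives $\Pi$.
\end{proof}

\subsection{The general case}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main1}]
Automorphy and $\iota$-ordinarity are preserved by base change and descent in soluble CM extensions over which the representations remain irreducible; see \cite[Proposition 6.5.13]{ACC} and the proof of \cite[Theorem 6.1.2]{ACC}. If $p=2$ we first adjoin $\sqrt{-1}$. This does not change $F_\infty$, and (A4) now holds.

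All further extensions will be linearly disjoint from the compositum of $F_\infty$ with the field cut out by $\rb$. The Galois group of this compositum has open Frattini subgroup, so it suffices to avoid a finite extension. This preserves hypothesis (3), (A4) and the group $\mu$.

Let $R$ consist of the places prime to $p$ at which $\rho$ or $\pi$ is ramified, together with two places prime to $p$ of distinct residue characteristics. The local conditions in (A1)--(A3), (A5) and (A6) hold over all sufficiently large finite extensions of the $F_v$, $v\in S_p\cup R$. For the conditions on roots of unity, note that the maximal unramified extension of a $p$-adic field contains only finitely many $p$-power roots of unity, and that the norm from a large unramified extension kills them.

We realize these local extensions in a soluble CM extension with $d>1$. As in the proof of \cite[Theorem 6.1.2]{ACC}, we then adjoin three imaginary quadratic fields, so that each prime which is ramified or lies below $S_p\cup R$ splits in one of them. Finally we choose $l$. Theorem \ref{thm:special} applies over the resulting field, and descent gives $\Pi$.

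Suppose that $\rho$ and $\pi$ are unramified at $v\nmid p$. We can choose $R$ not to contain $v$. Then $\Pi_v$ becomes unramified after base change, so its parameter has trivial monodromy. The semisimplification of the parameter is unramified by \cite{Var}. Hence $\Pi_v$ is unramified.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Here $p>n$. So $p$ is odd, $\mu=1$, and $\rb|_{G_{F_\infty}}$ is absolutely irreducible. We make the same reduction, but with extensions which split completely above $p$ and above a decomposed generic prime, and we drop the conditions at $p$ in (A1), (A3) and (A6). By including a cyclic totally real extension of degree at least $4$, we also arrange that for each place $\ov v\mid p$ of $F^+$ there is another, $\ov v'$, with $\sum_{\ov v''\neq\ov v,\ov v'}[F^+_{\ov v''}:\Q_p]\geq d/2$. The proof of Theorem \ref{thm:special} then applies with the following changes.

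Take $\Omega=1$, $\theta=1$ and maximal level above $p$, and omit the operators $U_{v,i}$. In the definition of $C_{Q,r}$, replace the permutation module at $p$ by the compact induction of $\V_\lambda^\vee$. The complexes are still perfect, by Proposition \ref{prop:perfect} with $K'$ acting trivially on $\V_\lambda/\varpi$.

For $v\mid p$, let $R_v$ be the crystalline lifting ring of weight $\lambda$. After a twist by a crystalline character the weights lie in $[0,p-2]$. So $R_v$ is a power series ring over $\OO$ in $n^2+d_vn(n-1)/2$ variables \cite[\S2.4.1]{CHT}. The dimensions of $\Lambda$ and $R_S$ both drop by $2nd$, so the dimension counts in Lemma \ref{lem:CG} and Step 1 remain valid.

Replace Theorem \ref{thm:ord} by \cite[Theorem 1.3]{CN}. Under our hypotheses it says that, modulo a nilpotent ideal of order bounded in terms of $n$ and $d$, the representation of Theorem \ref{thm:away} is a point of $R_v$ for each $v\mid p$. This condition passes to subrings, quotients and limits, and takes the place of \eqref{eq:ord} in \S\ref{sec:hecke}. In particular $r_\iota(\pi)$ has distinct Hodge--Tate weights. So in Step 1 the group $\mathbf G^0$ contains a regular cocharacter, and hence a separable element.

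We obtain a cuspidal representation which is unramified outside $R$. Its descent is unramified above $p$ because the extension splits there, and the other places are treated as before.
\end{proof}

\end{document}
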